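\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\HH}{\mathcal H}
\newcommand{\pa}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\ip}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Rigidity of isometries on weakly pseudoconvex domains]{Rigidity of Kobayashi and Carath\'eodory isometries on weakly pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D,G\subset\C^n$ be smoothly bounded pseudoconvex domains. We prove that every map $D\to G$ preserving the Kobayashi or the Carath\'eodory distance is holomorphic or conjugate holomorphic. No condition is placed on the Levi rank or the type of either boundary, and the map is not assumed to be smooth or surjective. For the Carath\'eodory distance, $D$ need not be pseudoconvex and $G$ may be any bounded domain. The proof combines a rigidity theorem at a single boundary point of $D$ with a unique continuation theorem for isometries of continuous Hermitian metrics.
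\end{abstract}

\maketitle

\section{Introduction}

\noindent The Kobayashi and Carath\'eodory distances of a domain are built from its complex structure, and it is a basic problem to decide when they determine that structure in return. Let $\Delta$ be the unit disc. For a bounded domain $D\subset\C^n$, $z\in D$ and $v\in\C^n$, put
\begin{itemize}
\item $C_D(z,v)=\sup\{|dh(z)v| : h\in\mathcal O(D,\Delta),\ h(z)=0\}$,
\item $K_D(z,v)=\inf\{1/a : a>0,\ \phi\in\mathcal O(\Delta,D),\ \phi(0)=z,\ \phi'(0)=av\}$.
\end{itemize}
Integration gives the inner Carath\'eodory distance $d^c_D$ and the Kobayashi distance $d^k_D$. The Carath\'eodory distance itself is given by $\tanh d_D^{Cara}(z,w)=\sup|h(w)|$, with $h$ as above. An \emph{isometry} $f:D\to G$ is any map that preserves one of these three distances. Following Balakumar, Mahajan and Verma \cite{BMV}, we call it \emph{rigid} if it is holomorphic or conjugate holomorphic.

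\medskip

The question whether isometries are rigid is raised in \cite{SV} and \cite{BMV}. The map $(z_1,\ov z_2)$ of the bidisc shows that some hypothesis is needed; a general conjecture excluding products is recorded in \cite{Ch}. For the Bergman metric of strongly pseudoconvex domains rigidity is due to Greene and Krantz \cite{GK}. For the metrics above, Seshadri and Verma \cite{SV} showed that an isometry of strongly pseudoconvex domains which is $C^1$ up to the boundary is CR or anti-CR there, and Kim and Krantz \cite{KK} treated Kobayashi isometries from such a domain onto the ball. Gaussier and Seshadri \cite{GS} proved rigidity for strongly convex domains. Edigarian extended this to strictly convex domains using ideas of Antonakoudis \cite{An}; see the account in \cite{Ch}. Recent work deals with bounded symmetric domains \cite{LW} and with special two-dimensional domains and manifolds \cite{Ch,E1,Gu}. Both \cite{GS} and \cite{BMV} list the question as open even for a pair of strongly pseudoconvex domains.

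On weakly pseudoconvex domains, the approach of \cite{BMV} is through boundary estimates. Bounds for the distances near a Levi corank one point are used there to extend certain isometries continuously, and to show that an isometry cannot take a strictly weakly spherical point to a strongly pseudoconvex one. This route meets serious obstacles in general. Edigarian has shown that on a finite type domain in $\C^3$ the invariant metrics need not be comparable and $d^k_D$ need not be Gromov hyperbolic \cite{E2}, and that a smoothly bounded pseudoconvex domain need not be Kobayashi complete \cite{E3}.

\medskip

Our aim is to answer the question for all smoothly bounded pseudoconvex domains. Smooth will always mean $C^\infty$.

\begin{thm}\label{thm1}
Let $D,G\subset\C^n$ be smoothly bounded pseudoconvex domains. Then every isometry $f:D\to G$ for $d^k$, $d^c$ or $d^{Cara}$ is holomorphic or conjugate holomorphic.
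\end{thm}

\noindent Thus ${\rm Aut}(D)$ has index at most two in the isometry group of $D$. If $D$ and $G$ are of finite type and $f$ is onto, then by \cite{BL} and \cite{Ca} it extends to a diffeomorphism of the closures, which preserves the Levi rank at each boundary point. For such domains this strengthens the conclusions of Theorems 1.5 and 1.7 of \cite{BMV}, with no restriction on the Levi corank.

In contrast with the strongly convex case \cite{GS}, the dimensions must be equal. If $G$ is a smoothly bounded convex domain with $\Delta\times\frac12\Delta\subset G\subset\Delta\times\C$, then $\la\mapsto(\la,\ov\la/2)$ is an isometry $\Delta\to G$. On the other hand, there are two situations in which no assumption on the boundary of $G$ is needed.

\begin{thm}\label{thm2}
Let $D\subset\C^n$ be a smoothly bounded domain, not necessarily pseudoconvex, and let $G\subset\C^n$ be any bounded domain. Then every isometry $f:D\to G$ for $d^{Cara}$ is rigid.
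\end{thm}

\begin{thm}\label{thm3}
Every Kobayashi isometry from the unit ball $\B^n$ onto a bounded domain in $\C^n$ is rigid.
\end{thm}

\noindent The last statement removes the strong pseudoconvexity assumed in \cite{KK}. Theorems \ref{thm1} and \ref{thm2} are reduced to a local problem by the following principle.

\begin{thm}\label{thm4}
Let $\Omega,\Omega'\subset\C^n$ be domains with continuous Hermitian metrics, and let $f:\Omega\to\Omega'$ be a $C^1$ map that preserves the lengths of tangent vectors. If $f$ is holomorphic on a nonempty open set, then it is holomorphic on $\Omega$.
\end{thm}

\noindent For smooth metrics this is a familiar consequence of twistor theory, but the metrics that arise from $K_D$ are not known to be smooth, or even Lipschitz, on the domains of Theorem \ref{thm1}. We use a Carleman estimate in which the metrics are never differentiated.

\medskip

To outline the local argument, fix a strongly convex boundary point $p$ of $D$ near the point of $\ov D$ farthest from the origin. We never determine where $f$ sends $p$. Instead we study the complex structure $I=f^*J$ near $p$, where $J$ is the standard one, using the fact that the rotations $e^{\theta I}$ preserve the infinitesimal metric. There are two cases.

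If $\pa D$ is spherical near $p$, then $I$ is orthogonal for the metric of the ball. When $I\ne\pm J$ we construct an $I$-holomorphic disc that is too large for $K_G$.

Otherwise we may take $p$ to be non-umbilical. The Chern--Moser curvature is then visible in the indicatrix. It forces $I$ to be orthogonal for a smooth metric close to that of the ball, and to agree with $\pm J$ in an almost normal direction. The derivatives of $I$ are not controlled under scaling, but an identity of Gauduchon determines its Lee form in $L^2$. This suffices to contradict the existence of a Diederich--Forn\ae ss exhaustion function on $G$, unless $I=\pm J$.

\section{Regularity and unique continuation -- Proof of Theorem \ref{thm4}}

\subsection{Regularity of isometries}
Let $F_D=C_D$ if the distance under consideration is $d^c$ or $d^{Cara}$. If it is $d^k$, let $F_D(z,\cdot)$ be the largest norm below $K_D(z,\cdot)$; the integrated form of this metric is again $d^k_D$ \cite{Ko}. In all cases $F_D(z,\cdot)$ is a complex norm and $C_D\le F_D\le K_D$. Each distance $d_D$ dominates a multiple of the Euclidean distance and is locally comparable to it. When $F_D$ is continuous,
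\begin{equation}\label{der}
\lim_{h\to0}d_D(z,z+hv)/|h|=F_D(z,v).
\end{equation}
The metric $C_D$ is always locally Lipschitz. See \cite{JP} for these facts.

We write $\delta_D$ for the Euclidean distance to $\pa D$. By Diederich and Forn\ae ss \cite{DF}, a smoothly bounded pseudoconvex domain has a smooth defining function $r$ such that
\begin{equation}\label{DF}
-(-r)^\eta\ \text{ is plurisubharmonic on the domain, for some }\eta\in(0,1).
\end{equation}

\begin{lem}\label{reg}
In Theorems \ref{thm1} and \ref{thm2}, $f$ is a $C^1$ diffeomorphism onto an open set and $f^*F_G=F_D$. Moreover $f$ preserves lengths for some continuous Hermitian metrics on $D$ and $G$.
\end{lem}

\begin{proof}
We first check that $F_D$ is locally H\"older in the Kobayashi case. Let $\phi\in\mathcal O(\Delta,D)$ with $z=\phi(0)$ in a fixed compact set. By the Cauchy estimates, $\phi$ maps a fixed disc $\{|\la|\le a\}$ into a fixed compact subset of $D$. The maximum principle and (\ref{DF}) give $-(-r\circ\phi)^\eta\le c\log|\la|$ for $a\le|\la|<1$, with $c>0$. Hence $\delta_D(\phi(\la))\ge c'(1-|\la|)^{1/\eta}$ on $\Delta$. If $z'$ is close to $z$ and $\ep=C|z-z'|^\eta$ with $C$ large, the disc $\phi((1-\ep)\la)+z'-z$ therefore lies in $D$. So $(1-\ep)K_D(z',\cdot)\le K_D(z,\cdot)$, and the same inequality holds for $F_D$. The argument applies to $G$ as well.

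The map $f$ is injective and locally bi-Lipschitz, hence open. By (\ref{der}), $f^*F_G=F_D$ almost everywhere. Let $h_D$ be the Binet--Legendre metric of $F_D$. Up to a dimensional constant, its dual assigns to a real covector $\xi$ the mean of $\xi^2$ over the unit ball of $F_D$. It is Hermitian because this ball is circled, and $f^*h_G=h_D$ almost everywhere. We now use two results from \cite[Theorem B and Section 2]{MT}: the Binet--Legendre metric of a locally H\"older Finsler metric is locally H\"older, and a bi-Lipschitz homeomorphism that preserves H\"older Riemannian metrics almost everywhere is a $C^1$ diffeomorphism. The lemma follows.
\end{proof}

\noindent For $n=1$ the lemma shows that $f$ is conformal or anticonformal.

\subsection{A Carleman estimate}
Let $\psi$ be a real quadratic polynomial on $\C^n$ with $\sum_j\psi_{z_j\ov z_j}>0$. For $\tau\ge1$ put
\[
L_j=e^{\tau\psi}\,\frac{\pa}{\pa\ov z_j}\,e^{-\tau\psi},\qquad L_j^*=-\frac{\pa}{\pa z_j}-\tau\psi_{z_j}.
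\]
Norms in this subsection are those of $L^2(\C^n)$.

\begin{lem}\label{carl}
If $A,S_{jk},E_k\in L^2(\C^n)$ satisfy $L_kA=\sum_jL_jS_{jk}+E_k$ as distributions for every $k$, then
\[
\|A\|\le C\Big(\sum\|S_{jk}\|+\sum\|E_k\|\Big),
\]
where $C$ depends only on $\psi$.
\end{lem}

\begin{proof}
We have $[L_j,L_k]=0$ and $[L_j^*,L_k]=2\tau\psi_{z_j\ov z_k}$. Let $a\in C_c^\infty$, and write $\|La\|^2=\sum\|L_ja\|^2$ and $\Box=\sum L_j^*L_j$. From
\[
\|L_ja\|^2=\|L_j^*a\|^2+2\tau\psi_{z_j\ov z_j}\|a\|^2
\]
we get, on summing, $\tau\|a\|^2\le C\|La\|^2$ and $\|L_j^*a\|\le\|La\|$. Since $\|La\|^2=\langle\Box a,a\rangle$, it follows that $\tau\|La\|^2\le C\|\Box a\|^2$. Next,
\[
\sum_{j,k}\|L_jL_ka\|^2=\sum_{j,k}\langle L_ja,L_k^*L_jL_ka\rangle\le\|\Box a\|^2+C\tau\|La\|^2\le C\|\Box a\|^2.
\]
Thus $\|L_j^*L_ka\|+\|L_ka\|\le C\|\Box a\|$. Pairing the $k$-th equation with $L_ka$ and summing gives
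\[
|\langle A,\Box a\rangle|\le C\Big(\sum\|S_{jk}\|+\sum\|E_k\|\Big)\|\Box a\|.
\]
It remains to see that $\Box(C_c^\infty)$ is dense. If $b\in L^2$ is orthogonal to it, then $\Box b=0$ and $b$ is smooth. For a real cut-off function $\chi$, integration by parts gives $\|L(\chi b)\|^2=\sum\|\chi_{\ov z_j}b\|^2$. So $\|\chi b\|\le C\sup|d\chi|\,\|b\|$, and dilating $\chi$ shows that $b=0$.
\end{proof}

\noindent\textit{Proof of Theorem \ref{thm4}:} Put $\nu_{ij}=\pa f_i/\pa\ov z_j$, and let $Z$ be the interior of $\{\nu=0\}$. Suppose $Z\ne\Omega$. Then some ball contained in $Z$ has a boundary point in $\Omega\setminus Z$. We take this point to be $0$, so that $\nu(0)=0$. After complex affine changes of coordinates we may assume that $df(0)$ is the identity and that the target metric $h$ is standard at $f(0)$. We may also assume that, with $x=\Re z_n$, the set $Z$ contains $\{x>C_0|z|^2\}$ near $0$, for some $C_0>0$.

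Let $\psi=x+Mx^2-(2C_0+1)|z|^2$, with $M$ so large that $\psi$ has positive Laplacian. For $|x|<1/M$ we have $x+Mx^2\le2\max(x,0)$. Hence
\begin{equation}\label{wt}
\psi\le-|z|^2\quad\text{on the support of $\nu$ near $0$.}
\end{equation}

The $h$-length of $df(e^{i\theta}v)$ does not depend on $\theta$. This says that the complex linear part $\pa f\cdot v$ and the antilinear part $\nu\ov v$ are orthogonal for the Hermitian product $h$, for all $v$. Both $\pa f$ and $h\circ f$ tend to the identity matrix at $0$. So the symmetric part $S=(\nu+\nu^T)/2$ satisfies $|S|\le\ep|\nu|$ near $0$, for any prescribed $\ep>0$. Also, as distributions,
\[
\frac{\pa\nu_{ij}}{\pa\ov z_k}=\frac{\pa S_{ij}}{\pa\ov z_k}+\frac{\pa S_{ik}}{\pa\ov z_j}-\frac{\pa S_{jk}}{\pa\ov z_i}.
\]
Let $\chi$ be a cut-off function with small support, equal to $1$ near $0$. Lemma \ref{carl}, applied to each $A=e^{\tau\psi}\chi\nu_{ij}$, gives
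\[
\|e^{\tau\psi}\chi\nu\|\le C\ep\|e^{\tau\psi}\chi\nu\|+C\big\|e^{\tau\psi}|d\chi|\nu\big\|.
\]
Choose the support so small that $C\ep\le1/2$. By (\ref{wt}) the last term is $O(e^{-c\tau})$ for some $c>0$. Letting $\tau\to\infty$, we find that $\chi\nu=0$ where $\psi>-c$. Thus $0\in Z$, a contradiction. \qed

\section{The invariant metrics near a strongly convex boundary point}

\noindent In this section $D\subset\C^n$, $n\ge2$, is any smoothly bounded domain, and $F_D$ is a field of complex norms with $C_D\le F_D\le K_D$.

\subsection{The model domain}
Write points of $\C^n$ as $(z,w)\in\C^{n-1}\times\C$ and vectors as $v=(v',v_n)$. Put
\[
\varrho=\Re w-|z|^2,\qquad\HH=\{\varrho>0\},\qquad t=-\tfrac12\log\varrho.
\]
The Kobayashi metric of $\HH$ is the K\"ahler metric $g_0$ of holomorphic sectional curvature $-4$. With $\omega=g_0(J\cdot,\cdot)$ we have
\begin{equation}\label{bus}
|dt|=1,\qquad d(-dt\circ J)=2\omega,\qquad\dv\nabla t=2n.
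\end{equation}
Each $x\in\HH$ is the image of $(0,1)$ under exactly one automorphism
\[
(z,w)\mapsto(z_0+cz,\ w_0+c^2w+2c\langle z,z_0\rangle),\qquad\Re w_0=|z_0|^2,\quad c=\varrho(x)^{1/2}.
\]
Composing it with the Cayley map $\zeta\mapsto(\zeta',1+\zeta_n)/(1-\zeta_n)$ gives a biholomorphism $\Theta_x:\B^n\to\HH$ with $\Theta_x(0)=x$. We identify $T_x\HH$ with $\C^n$ by means of $d\Theta_x(0)$. Then $g_0$ and $J$ become standard, and $\nabla t$ becomes $(0,-1)$. It spans the complex line $\ell=\{v'=0\}$.

\subsection{Scaling}\label{scal}
A point of $\ov D$ farthest from the origin has a neighbourhood $\Gamma$ in $\pa D$ consisting of strongly convex points whose real tangent hyperplanes miss $D$. We can choose $p\in\Gamma$ and local coordinates $(z,w)$ centred at $p$, holomorphic in $D$ and smooth up to the boundary, in which one of the following holds.

\medskip
\noindent\textbf{(S)} Near $p$, $D=\{\varrho>0\}$.

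\smallskip
\noindent\textbf{(N)} Near $p$, $D=\{\varrho>P(z)+\Phi(z,\Im w)\}$. Here $P\ne0$ is a real homogeneous polynomial of degree $k+2$, and $\Phi$ vanishes to weighted order at least $k+3$ when $z$ has weight $1$ and $w$ has weight $2$. If $n\ge3$, then $k=2$ and $P$ is harmonic of bidegree $(2,2)$. If $n=2$, then $k=4$ and $P=\Re(c_0z^4\ov z^2)$.

\medskip
Indeed, (N) is the Chern--Moser normal form \cite{CM}, truncated at a finite order, at a non-umbilical point. If all points of $\Gamma$ are umbilical, then $\Gamma$ is locally CR diffeomorphic to the sphere, by the theorem of Cartan and Chern--Moser. Lewy's extension theorem then gives (S).

For $s>0$ let $\Xi_s(z,w)$ be the point with coordinates $(sz,s^2w)$. Given a domain $\HH'\Subset\HH$, the map $\Xi_s$ embeds $\HH'$ holomorphically in $D$ for all small $s$. Put $F_s=\Xi_s^*F_D$.

\subsection{Expansion of the metric}
In case (N) define a function on $\C^n\setminus\ell$ by
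\[
W(v)=\frac{P(v')}{|v'|^2}\quad(n\ge3),\qquad W(v)=\frac{\Re(c_0v_1^2\ov v_2^2)}{|v_1|^2}\quad(n=2).
\]
Both fractions are in lowest terms over $\mathbb R$. For $n\ge 3$ this is because a nonzero harmonic polynomial is not divisible by the irreducible polynomial $|v'|^2$. Comparing denominators gives the following property.
\begin{equation}\label{stab}
\parbox{0.8\textwidth}{If $U\in O(2n)$ and $W\circ U-W$ agrees with a polynomial on a nonempty open set, then $U\ell=\ell$.}
\end{equation}
Let $\Sigma=\{|v|=1,\ |v'|\ge1/2\}$ and $\Sigma'=\{1/2\le|v|\le2,\ |v'|\ge1/4\}$.

\begin{prop}\label{exp}
Fix $\HH'\Subset\HH$ and let $s$ be small. On $\HH'\times\Sigma'$ we have $F_s(x,v)=|v|$ in case {\rm(S)}. In case {\rm(N)},
\begin{equation}\label{expn}
F_s(x,v)^2=|v|^2+\ep_x\big(W(v)+Q_x(v)+E_s(x,v)\big),\qquad\ep_x=s^k\varrho(x)^{k/2}.
\end{equation}
Here $Q_x$ is a real quadratic form, smooth in $x$ and independent of $s$. The function $E_s$ is smooth and tends to $0$ with all its derivatives as $s\to0$.
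\end{prop}

\noindent The proof uses Lempert's stationary discs and their left inverses \cite{Le}. That small almost tangential discs are complex geodesics is known; see \cite{Hu,BFW}, and \cite{GZ} for a use of such discs in detecting sphericity.

\begin{proof}
Let $v\notin\ell$ be a unit vector. The closed disc $\ov\Delta v$ misses the pole of the Cayley map. Near this disc, the preimage of $D$ under $\Xi_s\circ\Theta_x$ has a defining function
\[
\rho(\zeta)=|\zeta|^2-1+\ep\big(B_x(\zeta)+sB'(s,x,\zeta)\big),
\]
where $B'$ is smooth and
\[
B_x(\zeta)=c^{-2}|1-\zeta_n|^2\,P\Big(z_0+\frac{c\,\zeta'}{1-\zeta_n}\Big).
\]
Here $\ep=s^k$ in case (N), and the perturbation is absent in case (S). We treat $\ep$ and $s$ as independent parameters.

Use a unitary map, depending smoothly on $v$ locally, to arrange that $v=(1,0,\dots,0)$. Write $\rho_j=\pa\rho/\pa\zeta_j$. Consider holomorphic discs $\phi$ of class $C^{1/2}(\ov\Delta)$ with $\phi(0)=0$ and $\phi'(0)\in\mathbb Rv$. Impose on $\pa\Delta$ the equations
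\[
\rho\circ\phi=0,\qquad\Pi_-\big((\rho_j/\rho_1)\circ\phi\big)=0\quad(2\le j\le n),
\]
where $\Pi_-$ is the projection onto negative Fourier modes. For $\ep=0$ they are solved by $\phi(\la)=\la v$. The linearization there is
\[
h\mapsto\big(2\Re(\ov\la h_1),\ \Pi_-(\la\ov h_2),\dots,\Pi_-(\la\ov h_n)\big).
\]
It is an isomorphism, because $h_1/\la$ is an arbitrary holomorphic function that is real at $0$, and $h_2,\dots,h_n$ are arbitrary holomorphic functions vanishing to second order at $0$. The implicit function theorem gives solutions $\phi$ depending smoothly on $(x,v,\ep,s)$ for small $\ep,s$. As $\rho$ is plurisubharmonic near the disc and $\rho(0)<0$, we have $\rho\circ\phi<0$ on $\Delta$.

On $\pa\Delta$ the function $\la\rho_1(\phi(\la))$ is close to $1$. It is therefore a positive function times $e^{\gamma}$, with $\gamma$ holomorphic. By the second set of equations there is then a positive function $b$ on $\pa\Delta$ such that the covector
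\[
\tilde\phi(\la)=\la\,b(\la)\,\pa\rho(\phi(\la))
\]
extends holomorphically to $\Delta$. This property does not depend on the holomorphic coordinates or on the defining function, so we may return to the original affine coordinates of $D$. Since $\phi(\pa\Delta)\subset\Gamma$, every $y\in D$ satisfies
\[
\Re\big(\la^{-1}\tilde\phi(\la)\cdot(y-\phi(\la))\big)<0\qquad(|\la|=1).
\]
By the argument principle, $\tilde\phi\cdot(y-\phi)$ has exactly one zero $\pi(y)$ in $\Delta$. The map $\pi:D\to\Delta$ is holomorphic and $\pi\circ\phi={\rm id}$. Hence $C_D=F_D=K_D=1$ at $(\phi(0),\phi'(0))$.

In the coordinates $\zeta$ this says that $F_s(x,v)=1/|\phi'(0)|$, which settles case (S). In case (N), the right side is a smooth function of $(x,v,\ep,s)$, equal to $1$ when $\ep=0$. Let $h=\pa\phi/\pa\ep$ at $\ep=s=0$. Then $h'(0)=av$ with $a$ real, and $2\Re\langle h(\la),\la v\rangle+B_x(\la v)=0$ on $\pa\Delta$. Taking means gives
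\[
\frac{\pa}{\pa\ep}\Big|_{\ep=s=0}|\phi'(0)|^{-2}=-2a=\frac1{2\pi}\int_0^{2\pi}B_x(e^{i\theta}v)\,d\theta=c^k\big(W(v)+Q_x(v)\big).
\]
The last equality is a residue computation, carried out in Section \ref{means}. Taylor's formula and homogeneity in $v$ now give (\ref{expn}).
\end{proof}

Every unit vector $y$ satisfies $\Re\langle y,v\rangle\ge\sqrt3/2$ for some $v\in\Sigma$. A norm dominates its differential at any point, and the differential of $F_s(x,\cdot)$ at $v$ tends to $\Re\langle\cdot,v\rangle$. So in both cases, for small $s$,
\begin{equation}\label{low}
F_s(x,v)\ge\tfrac45|v|\qquad(x\in\HH',\ v\in\C^n).
\end{equation}

\subsection{A smooth metric with the same circle symmetries}
Call a linear complex structure $A$ on $T_x\HH$ \emph{admissible} if the rotations $e^{\theta A}$ preserve $F_s(x,\cdot)$. The structure $J$ is admissible. In case (S), an admissible $A$ satisfies $g_0(Av,v)=0$ on an open set of vectors, so it is $g_0$-orthogonal.

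In case (N) we need a smooth metric for which all admissible structures are orthogonal. The Binet--Legendre metric will not do, since it involves directions close to $\ell$, where we have no control of the derivatives of $F_s$. We average over frames instead.

\begin{prop}\label{sm}
In case {\rm(N)}, fix $\HH'\Subset\HH$. For small $s$ there are a smooth Riemannian metric $g_s$ and a smooth $g_s$-unit vector field $e_s$ on $\HH'$ such that
\begin{itemize}
\item[(i)] $g_s\to g_0$ and $e_s\to\nabla t$ in $C^2(\HH')$ as $s\to0$;
\item[(ii)] every admissible $A$ is $g_s$-orthogonal and satisfies $Ae_s=\pm Je_s$.
\end{itemize}
\end{prop}

\begin{proof}
Let $H\subset O(2n)$ be the stabilizer of $\ell$, and let $\mathcal N\subset GL(2n,\mathbb R)$ be the set of $L$ with $\dist(L,H)<1/10$ in the operator norm. Then $L\Sigma\subset\Sigma'$ for $L\in\mathcal N$. Put
\[
\mathcal D_x(L)=\int_\Sigma\Big|\frac{F_s(x,Lv)^2-|v|^2}{\ep_x}-W(v)\Big|^2dv.
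\]
Identify quadratic forms with symmetric matrices, and write the polar decomposition of $L$ as
\[
L=\big(1+\ep_x(S-Q_x)\big)^{1/2}U,\qquad S\text{ symmetric},\quad U\in O(2n).
\]
By (\ref{expn}), the expression inside the absolute value is $S(Uv)$ plus terms that are uniformly bounded on $\mathcal N$. So $S$ is uniformly bounded on $\{L\in\mathcal N:\mathcal D_x(L)\le1\}$, and $L-U=O(\ep_x)$ there. For bounded $S$ and $\dist(U,H)\le1/5$, the function $\mathcal D_x$, in the variables $(x,S,U)$, converges uniformly with two $x$-derivatives to
\[
\mathcal D_\infty(S,U)=\int_\Sigma\big|(S+W)(Uv)-W(v)\big|^2dv.
\]
This limit does not depend on $x$. It vanishes at $(0,1)$, and by (\ref{stab}) it vanishes only when $U\in H$.

Fix a small $\delta\in(0,1/20)$. By compactness there is $\gamma\in(0,1)$ such that $\mathcal D_\infty\le2\gamma$ and $\dist(U,H)\le1/5$ imply $\dist(U,H)<\delta$. Let $\beta\ge0$ be smooth, with $\beta(0)>0$ and $\beta=0$ on $[\gamma,\infty)$. For small $s$, the function $m_x=\beta\circ\mathcal D_x$ on $\mathcal N$ is nonzero and has compact support. Extend it by zero, and let $\mu_x$ be the probability measure proportional to $m_x$ times Haar measure.

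In the coordinates $(S,U)$, Haar measure is proportional to
\[
\det\big(1+\ep_x(S-Q_x)\big)^{-n-1/2}\,dS\,dU.
\]
Hence the density of $\mu_x$ converges, with two $x$-derivatives, to a density independent of $x$. Define quadratic forms on $T_x\HH$ by
\[
g_s(v)=\int|L^{-1}v|^2\,d\mu_x(L),\qquad q_s(v)=\int|(L^{-1}v)_n|^2\,d\mu_x(L).
\]
They are smooth in $x$. As $s\to0$, $g_s\to g_0$ in $C^2$, and $q_s$ converges in $C^2$ to a constant form within $2\delta$ of $|v_n|^2$. So $q_s$ has exactly two eigenvalues greater than $1/2$ with respect to $g_s$. Let $\ell_s$ be the corresponding plane, and let $e_s$ be the normalized $g_s$-projection of $\nabla t$ onto $\ell_s$. Then $e_s$ converges in $C^2$ to a constant vector within $O(\delta)$ of $\nabla t$. Letting $\delta$ tend to zero sufficiently slowly with $s$ gives (i).

If $A$ is admissible, then $\mathcal D_x(e^{\theta A}L)=\mathcal D_x(L)$. Since $m_x$ has compact support in $\mathcal N$, the function $\theta\mapsto m_x(e^{\theta A}L)$ is locally constant, hence constant. Thus $e^{\theta A}$ preserves $\mu_x$, and therefore $g_s$, $q_s$ and $\ell_s$. In particular $A$ and $J$ both restrict to orthogonal complex structures on the plane $\ell_s$. This proves (ii).
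\end{proof}

\section{Orthogonal complex structures and local rigidity}

\subsection{Three general facts}
\begin{lem}\label{smooth}
Let $g$ be a smooth Riemannian metric on a domain in $\C^n$, and let $f$ be a locally bi-Lipschitz homeomorphism of this domain onto an open set in $\C^n$. If $I=f^*J$ is $g$-orthogonal almost everywhere, then $f$ is a smooth diffeomorphism.
\end{lem}

\begin{proof}
The forms $\alpha=df_1\wedge\dots\wedge df_n$ and $f_j\alpha$ are pull-backs of closed forms, so they are closed. They have type $(n,0)$ for $I$, and the Jacobian of $f$ has constant sign almost everywhere. Hence the Hodge star of $g$ acts on them as a constant, and they are also coclosed. By elliptic regularity they are smooth. As $|\alpha|$ is locally bounded below, each $f_j$ is smooth.
\end{proof}

Now let $I$ be a smooth integrable complex structure, orthogonal for a smooth metric $g$. Extend all tensors complex multilinearly. The bundle $T_I^{0,1}$ is involutive and maximal isotropic. The Koszul formula therefore shows that
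\begin{equation}\label{par}
\nabla_XY\in T_I^{0,1},\quad\text{and hence}\quad R(X,Y,Y,X)=0,
\end{equation}
for all sections $X,Y$ of $T_I^{0,1}$. The curvature tensor of $g_0$ satisfies
\begin{equation}\label{curv}
R_0(X,Y,Y,X)=g_0(X,Y)^2-g_0(X,X)g_0(Y,Y)-3\,\omega(X,Y)^2.
\end{equation}
So when $g=g_0$, the form $\omega$ vanishes on $T_I^{0,1}$. Then $J$ preserves this maximal isotropic space, that is, $I$ commutes with $J$. This way of using the curvature comes from \cite{BMGR}. When $I$ and $J$ commute we have an orthogonal splitting into $J$-complex subspaces
\[
V_+=\ker(I-J),\qquad V_-=\ker(I+J).
\]
Put $a=\dim_\C V_-$ and $b=\dim_\C V_+$, so that $a+b=n$.

Finally, let $\omega_I=g(I\cdot,\cdot)$, and define the Lee form $\vartheta$ by $d\omega_I^{n-1}=\vartheta\wedge\omega_I^{n-1}$. In a real orthonormal frame $(X_i)$ put
\[
\Scal=\sum R(X_i,X_j,X_j,X_i),\qquad\Scal^*=\sum R(X_i,X_j,IX_j,IX_i).
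\]
We shall use Gauduchon's identity \cite{Ga}, whose proof is recalled in Section \ref{lee}:
\begin{equation}\label{gau}
2\dv\vartheta=|\vartheta|^2+\Scal^*-\Scal.
\end{equation}
Suppose that $g=g_0$ and that $I$ commutes with $J$ at a point. Every plane spanned by a vector in $V_+$ and a vector in $V_-$ has curvature $-1$. In an adapted frame only these planes contribute to the difference, and so
\begin{equation}\label{ab}
\Scal^*-\Scal=16ab.
\end{equation}

\subsection{The spherical case}
Here we regard $g_0$ as the Kobayashi metric of $\B^n$, with distance $d_0$. Let $B(R)$ be the $d_0$-ball of radius $R$ about $0$.

\begin{prop}\label{sph}
Let $f$ be a smooth diffeomorphism of $B(7)$ onto an open subset of a bounded domain $G\subset\C^n$. Suppose that $I=f^*J$ is $g_0$-orthogonal and that $K_G(f(0),df(0)v)\ge\frac45|v|$ for all $v$. Then $I=J$ or $I=-J$ on $B(7)$.
\end{prop}

\begin{proof}
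We know that $I$ commutes with $J$, and $a,b$ are constant by continuity. Suppose that $a,b>0$. Consider the complex affine subspaces $A_\pm(z)=z+V_\pm(z)$ of $\C^n$.

We claim that $A_-$ depends $I$-holomorphically on $z$. With types on the right taken for $J$, we have $T_I^{0,1}=V_+^{0,1}\oplus V_-^{1,0}$. Let $X\in T_I^{0,1}$ and let $Y$ be a section of $V_-^{1,0}$. Since $\nabla J=0$, (\ref{par}) gives $\nabla_XY\in V_-^{1,0}$. The connection of the ball is
\[
\nabla_XY=X(Y)+\frac{\langle X^{1,0},z\rangle Y+\langle Y,z\rangle X^{1,0}}{1-|z|^2},
\]
where $X(Y)$ is the componentwise derivative. Also $X(z)=X^{1,0}\in V_-^{1,0}$. It follows that $X(Y)\in V_-^{1,0}$. So the subbundle of the trivial bundle $\C^{1+n}$ spanned by $(1,z)$ and $\{0\}\times V_-^{1,0}$ is preserved by $\ov\pa_I$, which is the claim. Applied to $-I$, the claim shows that $A_+$ depends $I$-antiholomorphically on $z$.

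Consequently
\[
N=\{(z,x,y):x\in A_-(z),\ y\in A_+(z)\}
\]
is a closed complex submanifold, of dimension $n+a+b=2n$, of
\[
(B(7),I)\times(B(2),J)\times(B(2),-J).
\]
Consider the holomorphic projection $\pi(z,x,y)=(x,y)$ on $N$. The slices $A_\pm(z)\cap\B^n$ are totally geodesic and orthogonal at $z$. As $g_0$ has nonpositive curvature, points of $N$ satisfy
\begin{equation}\label{pyth}
d_0(z,x)^2+d_0(z,y)^2\le d_0(x,y)^2.
\end{equation}
Thus $z\in B(6)$, and $\pi:N\to B(2)\times B(2)$ is proper. The map $f$ identifies its fibres with compact analytic subsets of $\C^n$, so they are finite. Hence $\pi$ is a finite branched covering.

By (\ref{pyth}), the fibre over $(0,0)$ is the single point $(0,0,0)$. A tangent vector $(\dot z,\dot x,\dot y)$ to $N$ at this point satisfies $\dot x-\dot z\in V_-$ and $\dot y-\dot z\in V_+$. Therefore
\[
\dot z=\dot x_++\dot y_-,
\]
where the subscripts denote components in $V_\pm(0)$. So $d\pi$ is invertible there. It follows that $\pi$ has degree one and is a biholomorphism. Let $Z(x,y)$ be the first component of its inverse.

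Choose unit vectors $v_\pm\in V_\pm(0)$ and put $c=\tanh2>0.9$. The disc
\[
\la\mapsto f\big(Z(c\la v_+,\,c\ov\la v_-)\big)
\]
is holomorphic, lies in $G$, and has derivative $c\,df(0)(v_++v_-)$ at $0$. The hypothesis on $K_G$ gives $\frac45\sqrt2\,c\le1$, which is false.
\end{proof}

\subsection{The non-umbilical case}
We first choose weights on $\HH$. For each $\kappa\in(0,1)$ there is a function $\chi$, the square of a real $C_c^\infty$ function, such that
\begin{equation}\label{chi}
\int\chi\,dV_{g_0}=1,\qquad\int\chi\,|\sigma+2n\,dt|^2\,dV_{g_0}\le\kappa^2,\qquad\text{where }\sigma=d\chi/\chi.
\end{equation}
Indeed, in the coordinates $(z,\Im w,t)$ the volume form is a constant times $e^{2nt}$ times Lebesgue measure. Take $\chi$ proportional to
\[
e^{-2nt}\,\alpha(t/T)^2\,\beta(z/M,\Im w/M^2)^2,
\]
with fixed bump functions $\alpha,\beta$. The factor $\alpha$ contributes $O(T^{-2})$ to the second integral. For fixed $T$ the factor $\beta$ contributes $O(M^{-2})$. So it suffices to take $T$ large and then $M$ large.

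\begin{prop}\label{non}
Assume case {\rm(N)}. Let $f$ be a $C^1$ diffeomorphism of $D$ onto an open subset of a bounded domain $G\subset\C^n$, with $f^*F_G=F_D$. Suppose that $f$ is not rigid on any nonempty open set. Let $u$ be a locally Lipschitz function on $G$ such that $-e^{-\eta u}$ is plurisubharmonic for some $\eta>0$, and put $u_s=u\circ f\circ\Xi_s$. Then, for $\chi$ as in (\ref{chi}),
\[
\limsup_{s\to0}\int\chi\,|du_s|^2\,dV_{g_0}\le C\kappa/\eta^2,
\]
where $C$ depends only on $n$.
\end{prop}

\begin{proof}
Fix a domain $\HH'\Subset\HH$ containing the support of $\chi$. Let $g=g_s$ and $e=e_s$ be given by Proposition \ref{sm}. The structure $I=(f\circ\Xi_s)^*J$ is admissible at every point. So it is $g$-orthogonal, and by Lemma \ref{smooth} it is smooth. Replacing $I$ by $-I$ if necessary, which does not affect plurisubharmonicity, we have $Ie=Je$ on $\HH'$. Below, $o(1)$ refers to $s\to0$ and is uniform on $\HH'$.

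\medskip
\noindent\textit{Step 1: $I$ almost commutes with $J$.} Since $g\to g_0$ in $C^2$, (\ref{par}) and (\ref{curv}) show that the restriction of $\omega$ to $T_I^{0,1}$ is $o(1)$. By compactness, at each point $I$ is within $o(1)$ of a $g_0$-orthogonal structure that commutes with $J$ and equals $J$ on $\ell$. The dimensions $a,b$ of this structure are constant on $\HH'$, by the continuity of $I$. They may depend on $s$, but always $a\le n-1$. By (\ref{ab}),
\begin{equation}\label{ab2}
\Scal^*-\Scal=16ab+o(1)\qquad\text{for }(g,I).
\end{equation}

\medskip
\noindent\textit{Step 2: $a\ne0$ for small $s$.} Suppose that $a=0$, so that $I=J+o(1)$. Then $T_I^{0,1}$ is the graph of a map $\mu:T_J^{0,1}\to T_J^{1,0}$ with $\mu=o(1)$. Isotropy gives $g(\mu X,Y)=-g(X,\mu Y)$.

The form $\theta=g(e,\cdot)+ig(Je,\cdot)$ has type $(1,0)$ for both $I$ and $J$. Both structures are integrable, so $d\theta$ vanishes on $T_J^{0,1}$ and on $T_I^{0,1}$. Moreover $\theta\to dt-i\,dt\circ J$ in $C^1$. By (\ref{bus}), $d\theta=2i\,g(J\cdot,\cdot)+o(1)$. For unit vectors $X,Y\in T_J^{0,1}$ we obtain
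\[
0=d\theta(\mu X,Y)+d\theta(X,\mu Y)+d\theta(\mu X,\mu Y)=-4g(\mu X,Y)+o(1)|\mu|.
\]
Hence $\mu=0$ for small $s$. Then $f$ is rigid on $\Xi_s(\HH')$, contrary to assumption. So
\begin{equation}\label{range}
1\le a\le n-1.
\end{equation}

\medskip
\noindent\textit{Step 3: the Lee form.} For real $1$-forms write $\ip{\alpha}{\beta}=\int\chi\,g(\alpha,\beta)\,dV_g$, with norm $\|\cdot\|$. From now on $s$ is so small that all $o(1)$ terms are bounded by $\kappa$, and constants depend only on $n$. In particular $\|\sigma+2n\,dt\|=O(\kappa)$ and $\|dt\|^2=1+O(\kappa)$.

Let $\Lambda_I$ denote the inner product of a $2$-form with $\omega_I$. We have
\[
\alpha\wedge(-\beta\circ I)\wedge\frac{\omega_I^{n-1}}{(n-1)!}=g(\alpha,\beta)\,dV_g,
\]
with the orientation given by $I$. So Stokes' theorem yields
\begin{equation}\label{ibp}
\int\chi\,\Lambda_I\,d(-\beta\circ I)\,dV_g=-\ip{\sigma+\vartheta}{\beta}.
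\end{equation}

Multiply (\ref{gau}) by $\chi$, integrate, and use (\ref{ab2}). The result is
\[
-2\ip{\sigma}{\vartheta}=\|\vartheta\|^2+16ab+O(\kappa).
\]
This shows first that $\|\vartheta\|\le C$, and then that
\begin{equation}\label{e1}
4n\ip{dt}{\vartheta}=\|\vartheta\|^2+16ab+O(\kappa).
\end{equation}
Next apply (\ref{ibp}) to the form $\beta$ defined by $\beta\circ I=dt\circ J$. Since $I\nabla t=J\nabla t+o(1)$, we have $\beta=dt+o(1)$. By (\ref{bus}), $\Lambda_Id(-\beta\circ I)=2\Lambda_I\omega=2(b-a)+o(1)$. Hence $2(b-a)=2n-\ip{dt}{\vartheta}+O(\kappa)$, that is,
\[
\ip{dt}{\vartheta}=4a+O(\kappa).
\]
Now (\ref{e1}) gives $\|\vartheta\|^2=16a^2+O(\kappa)$. Expanding the square, we conclude that
\begin{equation}\label{e2}
\|\vartheta-4a\,dt\|\le C\sqrt\kappa.
\end{equation}

\medskip
\noindent\textit{Step 4: two traces of a positive current.} Let $\gamma=d(-du_s\circ I)$. The hypothesis on $u$ says that
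\[
\gamma\ge\eta\,du_s\wedge(-du_s\circ I)
\]
as $(1,1)$-currents for $I$. In particular $\gamma$ is positive and has measure coefficients. Put
\[
\mathcal M=\int\chi\,\Lambda_I\gamma\,dV_g,\qquad m=\ip{dt}{du_s}.
\]
Then
\begin{equation}\label{e3}
\mathcal M\ge\eta\|du_s\|^2,
\end{equation}
while (\ref{ibp}) and (\ref{e2}) give
\begin{equation}\label{e4}
\mathcal M=(2n-4a)m+O(\sqrt\kappa)\|du_s\|.
\end{equation}

Now use (\ref{ibp}) for the K\"ahler structure $(g_0,J)$, whose Lee form is zero, with $\beta$ defined by $\beta\circ J=du_s\circ I$. Here $\beta(\nabla t)=-du_s(IJ\nabla t)=du_s(\nabla t)+o(1)|du_s|$. So
\[
\int\chi\,\Lambda_J\gamma\,dV_{g_0}=2nm+O(\kappa)\|du_s\|.
\]
A positive $(1,1)$-form for $I$ is a sum of terms $\xi\wedge(-\xi\circ I)$ with $\xi$ real. On such a term $\Lambda_I$ equals $|\xi|_g^2$, and $|\Lambda_J|$ is at most $(1+o(1))|\xi|_g^2$. Hence $|\Lambda_J\gamma|\le(1+o(1))\Lambda_I\gamma$ as measures. Since $\mathcal M\le C\|du_s\|$ by (\ref{e4}), it follows that
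\begin{equation}\label{e5}
2n|m|\le\mathcal M+O(\kappa)\|du_s\|.
\end{equation}
By (\ref{range}), $|2n-4a|\le2n-4$. So (\ref{e4}) and (\ref{e5}) give $|m|\le C\sqrt\kappa\|du_s\|$, and then $\mathcal M\le C\sqrt\kappa\|du_s\|$. Together with (\ref{e3}) this yields $\|du_s\|\le C\sqrt\kappa/\eta$, as required.
\end{proof}

\section{Proof of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}

\noindent The proofs of the first two theorems begin in the same way. By Lemma \ref{reg} we may assume that $n\ge2$. Suppose that $f$ is not rigid. By Theorem \ref{thm4}, applied to $f$ and to $\ov f$, it is not rigid on any nonempty open set. Choose $p$ as in Section \ref{scal}.

In case (S), identify $B(7)$ with a domain $\HH'\Subset\HH$ by the Cayley map, and take $s$ small. The structure $(f\circ\Xi_s)^*J$ is admissible, hence $g_0$-orthogonal. So $f\circ\Xi_s$ is smooth by Lemma \ref{smooth}. By (\ref{low}) and $F_G\le K_G$, Proposition \ref{sph} applies and shows that $f$ is rigid on an open set. This is a contradiction, so we are in case (N). It remains to find a function $u$ that violates Proposition \ref{non}.

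We shall use the following estimate. For fixed $y_0\in D$ and each of the three distances,
\begin{equation}\label{log}
d_D(y_0,y)=-\tfrac12\log\delta_D(y)+O(1)\qquad\text{for $y\in D$ near $p$}.
\end{equation}
The upper bound follows from interior tangent balls. For the lower bound, map $D$ into a half-plane by the affine function that defines the tangent hyperplane at the point of $\Gamma$ nearest to $y$.

\medskip
\noindent\textit{Proof of Theorem \ref{thm1}:} Let $r$ be a defining function for $G$ satisfying (\ref{DF}), and put $u=-\log(-r)$. Then $-e^{-\eta u}$ is plurisubharmonic.

By (\ref{log}), $f\circ\Xi_s$ tends to $\pa G$ as $s\to0$, uniformly on the support of $\chi$. At a point $y\in G$ close to $\pa G$, let $X$ be $\delta_G(y)$ times the unit normal at the nearest boundary point. Then $F_G(y,X)\le K_G(y,X)\le1$ and $|du(X)|\ge1/2$. Pulling $X$ back and using (\ref{low}), we get $|du_s|\ge2/5$ on the support of $\chi$ for small $s$. Proposition \ref{non} now gives $4/25\le C\kappa/\eta^2$. This is false for small $\kappa$. \qed

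\medskip
\noindent\textit{Proof of Theorem \ref{thm2}:} Put $u=2\log\cosh d_G^{Cara}(f(y_0),\cdot)$. This function is locally Lipschitz, and
\[
-e^{-u}=\sup\big\{|h|^2:h\in\mathcal O(G,\Delta),\ h(f(y_0))=0\big\}-1
\]
is plurisubharmonic. On the support of $\chi$, and for small $s$, $\delta_D\circ\Xi_s$ is comparable to $s^2\varrho$ with constants independent of $\chi$. Since $f$ is an isometry, (\ref{log}) gives
\[
u_s=2t-2\log s+w_s,\qquad|w_s|\le C_1,
\]
with $C_1$ independent of $\chi$. Working in the metric $g_0$ and using (\ref{bus}) and (\ref{chi}), we find
\[
\int\chi\,du_s(\nabla t)\,dV_{g_0}=2-\int\chi\,w_s\,\langle\sigma+2n\,dt,dt\rangle\,dV_{g_0}\ge2-C_1\kappa.
\]
So $\int\chi|du_s|^2dV_{g_0}\ge1$ when $\kappa$ is small. This again contradicts Proposition \ref{non}. \qed

\medskip
\noindent\textit{Proof of Theorem \ref{thm3}:} Let $f$ be a Kobayashi isometry of $\B^n$ onto $G$. Then $G$ is complete hyperbolic, hence taut, so $K_G$ and $F_G$ are continuous \cite{JP}. By (\ref{der}), $f^*F_G$ is the norm of $g_0$ almost everywhere. Hence $f^*J$ is $g_0$-orthogonal almost everywhere, and Lemma \ref{smooth} shows that $f$ is a smooth diffeomorphism. Apply Proposition \ref{sph} to $f$ composed with automorphisms of $\B^n$. It gives $f^*J=\pm J$ at every point, and the sign is constant by continuity. \qed

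\section{Appendix}

\subsection{The circle means in Proposition \ref{exp}}\label{means}
Let $q(z)$ be a polynomial of bidegree $(j,l)$ with $j\ge l$; the case $j<l$ follows by conjugation. Put $B(\zeta)=|1-\zeta_n|^2q(\zeta'/(1-\zeta_n))$. For a unit vector $v\notin\ell$, the mean of $B(\la v)$ over $|\la|=1$ is
\[
\frac{q(v')}{2\pi i}\oint\la^{j-2}(1-\la v_n)^{1-j}(\la-\ov v_n)^{1-l}\,d\la.
\]
If $j\ge2$ and $l\le1$, the integrand is holomorphic and the mean is zero. If $j,l\le1$, then $B$ is a polynomial of degree at most one in each of $\zeta$ and $\ov\zeta$, so the mean is the restriction of a quadratic form to the unit sphere. If $l=2$, the residue at $\ov v_n$ gives
\[
q(v')\,\ov v_n^{\,j-2}\,|v'|^{2-2j}.
\]

Now expand $c^{-2}P(z_0+cz)$. Its part of highest degree is $c^kP(z)$, which contributes $c^kW(v)$ in both cases $n\ge3$ and $n=2$. For $n\ge3$ all other terms have $\min(j,l)\le1$. For $n=2$ there are in addition multiples of $z^2\ov z^2$, $z^3\ov z^2$ and $z^2\ov z^3$. These contribute multiples of $|v_1|^2$, $v_1\ov v_2$ and $\ov v_1v_2$. So the lower order terms together contribute a real quadratic form, smooth in $x$, which we call $c^kQ_x$.

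\subsection{Gauduchon's identity}\label{lee}
Write $\nabla=\nabla^0+A$, where $A_X=\frac12I\,\nabla_XI$. The connection $\nabla^0$ is metric and preserves $I$-types, while $A_X$ is skew and interchanges them. By (\ref{par}) and conjugation, $A_XY=0$ when $X$ and $Y$ have the same type. Let $(Z_i)$ be a frame of $T_I^{1,0}$ with $g(Z_i,\ov Z_j)=\delta_{ij}$, and put $N=\sum A_{Z_j}\ov Z_j$. The usual formula $\vartheta^\sharp=-I\sum(\nabla_{X_i}I)X_i$ becomes $\vartheta^\sharp=-2(N+\ov N)$.

The type-reversing part of $R(Z_i,Z_j)$ is $(\nabla^0_{Z_i}A)_{Z_j}-(\nabla^0_{Z_j}A)_{Z_i}$. Therefore
\begin{align*}
\Scal-\Scal^*&=4\sum R(Z_i,Z_j,\ov Z_j,\ov Z_i)=8\sum g(\nabla^0_{Z_i}N,\ov Z_i)\\
&=8\big(\dv N+g(N,\ov N)\big).
\end{align*}
Taking real parts gives $\Scal-\Scal^*=-2\dv\vartheta+|\vartheta|^2$, which is (\ref{gau}).

\end{document}
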